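\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts,amsthm,microtype}
\usepackage[margin=3cm]{geometry}
\title[Hochschild cohomology of category $\mathcal O$]{Hochschild cohomology of category $\mathcal O$:\\ attracting sets and Stokes data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\hK}{\widehat{\mathcal K}}
\newcommand{\cP}{\mathcal P}
\newcommand{\mg}{\mathfrak g}
\newcommand{\mt}{\mathfrak t}
\newcommand{\mn}{\mathfrak u}
\newcommand{\kk}{\mathbf k}
\newcommand{\sH}{\mathsf H}
\newcommand{\sT}{\mathsf T}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
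\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\act}{\mathrm{act}}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{definition*}{Definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{ex}[theorem]{Example}

\begin{document}
\begin{abstract}
We determine the bigraded Hochschild cohomology of every block of the BGG category $\cO$, and of the principal block of every parabolic category $\cO$, for an arbitrary complex semisimple Lie algebra. It is given by the Tor groups of one explicit commutative ring attached to the Bruhat graph. For the principal block of $\cO$, this also describes the cup product up to a filtration.

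The proof realizes Hochschild cohomology as the cohomology of a fiber product of an attracting and a repelling family, and computes it by localization at torus fixed points. The required parity vanishing comes from the irregular Riemann--Hilbert correspondence. The extended Khovanov arc algebras $K_m^n$ are a special case, and we show that the obstruction groups to their intrinsic formality are non-zero in every even degree from $4$ to $2mn-4$ when $m,n\ge2$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The blocks of category $\cO$ are among the best understood finite dimensional algebras in Lie theory. They are quasi-hereditary and Koszul, and they have models in terms of sheaves on flag varieties (\cite{Soe}, \cite{BGS}). Their Hochschild cohomology, which contains the center and controls derivations, deformations and formality, is much less well understood.

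Soergel \cite{Soe} identified the center of the principal block with the coinvariant algebra. For parabolic category $\cO$ in type $A$, the center is the cohomology of a Springer fiber, by work of Brundan \cite{Bru} and Stroppel \cite{Str09}. The degree two part of the center of the Koszul dual governs the graded deformations studied in \cite{BLPPW}.

Higher groups have been studied mostly for the extended arc algebras $K_m^n$, which describe the maximal parabolics in type $A$. Stroppel \cite[Conjecture 2.7]{Str10} predicted that $\HH^i(K^n_m)_{2-i}$ vanishes for $i\neq0$, which would make these algebras intrinsically formal. This holds if $m$ or $n$ is $1$ (\cite{ST}). For $m,n\geq 2$, Barmeier and Wang \cite{BW} disproved it by showing that the group with $i=2mn-4$ is one-dimensional. Recently Grimont \cite{Gri} treated the type $D$ arc algebra of rank four. Both papers work with quivers and relations. As far as we know, the full Hochschild cohomology has not been determined for the principal block of $\cO$, or for the arc algebras, beyond small cases. In this paper we determine it in all types.\\

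Our method resembles the work of Stroppel and Webster \cite{SW} on 2-block Springer fibers. They realize the morphism spaces of the arc algebra as the cohomology of a fiber product of (closures of) attracting sets for a torus action, which they then analyze with the help of its fixed points. We give a similar description of the endomorphisms of the identity functor. Let $X$ be the flag variety. The attracting and repelling sets of the identity in the group are opposite unipotent subgroups $U$ and $U^-$, and moving the diagonal by them gives two maps
\[
U\times X\longrightarrow X\times X\longleftarrow U^-\times X .
\]
The fiber product is a family of Springer fibers over $UU^-$. We show that its compactly supported cohomology is the Hochschild cohomology. Its torus fixed points are labeled by the Weyl group $W$, and they lead to the following ring.

\begin{definition*}
Let $\mt$ be a Cartan subalgebra and let $S=\Sym(\mt^*\oplus\mt)$, with $\mt^*$ in bidegree $(1,0)$ and $\mt$ in bidegree $(0,1)$. The {\bf doubled Bruhat ring} is the $S$-algebra
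\[
R=\Big\{(f_w)\in\bigoplus_{w\in W}S\ \Big|\ f_w-f_{s_\al w}\in(\al,\,w^{-1}\al^\vee)\text{ for all $w$ and all roots }\al\Big\}.
\]
We write $\sT_p^{a,b}$ for the part of $\Tor^S_p(R,\C)$ of bidegree $(a,b)$.
\end{definition*}

Let $W$ act on $S$ through $\mt$ only, and on $R$ by $(v\cdot f)_w=v(f_{wv})$. Then $W$ acts on each $\sT^{a,b}_p$. For a standard parabolic subgroup $P$, let $W_P$ be the Weyl group of its Levi factor and $\ell_P$ the number of reflections in $W_P$. Let $A_P$ be the basic algebra of the principal block of parabolic category $\cO$, with its Koszul grading. Our main result is the following (see Theorems~\ref{principal} and \ref{parabolic}).

\begin{theorem*}
For every complex semisimple Lie algebra and every $P$ we have
\[
\HH^i(A_P)_j\cong\bigoplus \operatorname{Hom}_{W_P}(\sgn,\sT_p^{a,b}),
\]
where the sum is over all $p,a,b$ with $i=2(a-\ell_P)-p$ and $j=2(b-a+\ell_P)$. For a block of $\cO$ with singularity $W_P$, the same formula holds with $i=2b-p$ and $j=2(a-b-\ell_P)$. For the principal block of $\cO$, the Hochschild cohomology ring has a finite filtration whose associated graded ring is $\Tor^S_\bullet(R,\C)$.
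\end{theorem*}

So all these groups can be read off from the minimal free resolution of a single module over a polynomial ring. We do not prove that the filtration splits multiplicatively, and for the other blocks our statement is only additive.\\

The paper is organized as follows. In Section~\ref{sec:kernel} we turn the diagonal bimodule into a sheaf on $X\times X$, and deform it in two directions, by equivariance and by monodromy. These account for the two sets of variables in $S$. In Section~\ref{sec:attr} we describe its Ext-algebra as the cohomology of a fiber product in two ways.

Both fiber products have odd cohomology, so the usual fixed point arguments do not apply directly. In Section~\ref{sec:stokes} we show that an infinite cover of the second one is biholomorphic to a moduli space of irregular connections, which does have a paving. Section~\ref{sec:fixed} identifies the deformed Ext-algebra with a completion of $R$. In Section~\ref{sec:HH} we deduce the theorem and construct explicit classes. In particular, we find that $\HH^i(K_m^n)_{2-i}\neq0$ for all $m,n\geq2$ and \emph{all} even $i$ with $4\le i\le 2mn-4$.\\

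Several other ideas we use have appeared before. Hochschild cohomology of sheaf categories is studied through the kernel of the identity functor in \cite{Kop}. Our second fiber product reflects the description of the Serre functor as a full twist in \cite{BBM}, and it is a version of the Steinberg variety which Trinh \cite{Tri} attaches to this braid. The passage from such varieties to irregular connections is due to Boalch \cite{Boa}, and its relation to affine Springer fibers is developed in \cite{BBAMY}. Congruences like those defining $R$ describe the homology of unramified affine Springer fibers (\cite{GKM}, \cite{BAL}). The strategy of adding a second set of variables, proving parity and then localizing was used by Gorsky and Hogancamp \cite{GH} for the link homology of the full twist in type $A$. From the papers in this paragraph, our proofs rely only on Boalch's theorem.

\section*{Preliminaries}

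Vector spaces and cohomology groups are over $\C$ unless other coefficients are shown, and all functors on sheaves are derived. For a graded algebra $A$, we denote by $\HH^i(A)_j$ the classes of $i$-cochains which raise the degree by $j$.

Let $G$ be a simply connected complex semisimple group with opposite Borel subgroups $B=TU$ and $TU^-$. We write $\mg,\mt,\mn,\mn^-$ for the Lie algebras of $G,T,U,U^-$, and put $r=\dim T$ and $\ell=\dim U$. Let $\Lambda\subset\mt$ be the cocharacter lattice, and let $\delta\in \Sym\mt^*=H_T^\bullet(\mathrm{pt})$ be the product of the positive roots. For $P\supseteq B$ the variety $X_P=G/P$ has dimension $\ell-\ell_P$. We drop the subscript $P$ when $P=B$.

Let $D(X_P)$ be the bounded derived category of sheaves constructible with respect to the $U$-orbits. We use the following facts.
\begin{enumerate}
\item[(O1)] The perverse sheaves in $D(X_P)$ form the principal block of parabolic category $\cO$. Its minimal projective generator $\cP$ generates $D(X_P)$ and has no higher self-extensions there. The algebra $A_P=\End(\cP)$ is Koszul (\cite[\S\S1.1, 3.3, 3.5]{BGS}).
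\item[(O2)] We may pass to \'etale sheaves in large characteristic as in \cite[\S6.1]{BBD}, and so obtain actions of Frobenius. By {\it weight spaces} we mean the corresponding sums of generalized eigenspaces. The sheaf $\cP$ has a mixed structure for which the degree $j$ part of $A_P$ is its part of weight $-j$ (\cite[\S4.4]{BGS}).
\item[(O3)] The Koszul dual $A_P^!$ describes the integral blocks of $\cO$ with singularity $W_P$ (\cite[Theorem 1.1.3]{BGS}). Every block of $\cO$ is equivalent to an integral block for a Lie algebra whose Weyl group is the integral Weyl group of the block (\cite[Theorem 11]{Soe}). Finally, $\HH^{i+j}(A_P^!)_{-j}\cong\HH^i(A_P)_j$ (\cite{Kel}).
\end{enumerate}
For a non-integral block, our theorem is to be read through the equivalence in (O3).

\section{The diagonal bimodule and its deformation}\label{sec:kernel}

\subsection{Bimodules as sheaves}
Let $\Delta:X_P\to X_P\times X_P$ be the diagonal. Define
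\[
\mu_+:U\times X_P\to X_P\times X_P,\qquad \mu_-:U^-\times X_P\to X_P\times X_P
\]
by the formula $(g,x)\mapsto(x,gx)$, and put $\cK_P=\mu_{+!}\C$. This complex is equivariant for $U\times U$ and for the diagonal torus. The inclusion of $\{1\}\times X_P$ in $U\times X_P$ gives a Gysin map $\iota:\Delta_*\C\to\cK_P[2\ell]$.

\begin{lemma}\label{adj}
If $F$ is equivariant for $U$ acting on the second factor of $X_P\times X_P$, then composition with $\iota$ is an isomorphism
\[
\RHom(\cK_P,F)\cong\RG(X_P,\Delta^!F)[2\ell].
\]
\end{lemma}
\begin{proof}
Let $\act,\pr:U\times X_P^2\to X_P^2$ be the action and the projection. Then $\cK_P=\act_!\pr^*\Delta_*\C$ and $\act^!F\cong\pr^*F[2\ell]$. So the left side is $\RHom(\pr^*\Delta_*\C,\pr^*F)[2\ell]$. Since $U$ is contractible, $\pr^*$ is fully faithful. Hence $!$-restriction to $1\in U$ identifies this with the right side. Under adjunction, that restriction is composition with $\iota$.
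\end{proof}

\begin{proposition}\label{kernel}
There is an isomorphism of algebras $\HH^\bullet(A_P)\cong\Ext^\bullet(\cK_P,\cK_P)$ which sends internal degree $j$ to weight $-j$.
\end{proposition}
\begin{proof}
Let $\mathcal G=\mathbb D\cP\boxtimes\cP$, where $\mathbb D$ is Verdier duality. By (O1) and the K\"unneth formula, $\mathcal G$ has no self-extensions in non-zero degree, and $\End(\mathcal G)=A_P^{\mathrm{op}}\otimes A_P$. It generates the category of complexes constructible with respect to products of Schubert cells, and this category contains $\cK_P$. Thus $\RHom(-,\mathcal G)$ is a fully faithful contravariant functor from it to the derived category of bimodules. By Lemma~\ref{adj}, it sends $\cK_P[2\ell]$ to
\[
\RG(X_P,\Delta^!(\mathbb D\cP\boxtimes\cP))=\RHom(\cP,\cP)=A_P,
\]
with the regular bimodule structure. This gives an anti-isomorphism of Ext-algebras, which is an isomorphism because Hochschild cohomology is graded commutative. The construction commutes with Frobenius, so the last claim follows from (O2).
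\end{proof}

\subsection{Twisted coefficients}
Now let $P=B$. Let $\kk$ be the completion of $\Sym\mt$ at the origin. Let $\cE$ be the rank one local system of $\kk$-modules on $T$ with stalk $\kk$ at $1$ and monodromy $e^\nu$ along $\nu\in\Lambda=\pi_1(T)$. The map $\nu\mapsto e^\nu$ identifies $\kk$ with the completion of $\C[\Lambda]$ at the augmentation ideal.

Given a $T$-torsor over a space, a {\it twisted sheaf} is a sheaf of $\kk$-modules on the torsor which has the form $F\boxtimes\cE$ in local trivializations (see \cite{Kas}). Locally these are ordinary sheaves of $\kk$-modules on the base, and the usual operations are defined for them. A trivialization of the torsor turns twisted sheaves into ordinary ones. Changing it by a map $t$ to $T$ tensors them with $t^*\cE^{\pm1}$. We suppress this sign, which amounts to the automorphism $-1$ of $\mt$. Applying $\otimes^L_\kk\C$ removes the twist.

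On $X\times X$ we use the torsor $(G/U\times G/U)/T$. It is $G\times G$-equivariant and has a $G$-invariant section over the diagonal. Hence its pullbacks under $\mu_\pm$ are canonically trivial, and we obtain a twisted complex $\hK=\mu_{+!}\kk$ with $\hK\otimes^L_\kk\C=\cK$.

\begin{definition}
We put $\sH=\Ext^\bullet(\hK,\hK)$. We denote by $\sH_T$ the same Ext-algebra taken equivariantly for the diagonal action of $T$. It is an algebra over $\widehat S=\Sym\mt^*\otimes\kk$.
\end{definition}

Lemma~\ref{adj} holds with the same proof for twisted complexes, and $T$-equivariantly.

\section{Attracting sets and their intersections}\label{sec:attr}

\subsection{A family of Springer fibers}
Conjugation by a suitable cocharacter contracts $U^-$ to the identity. We use this in the following form.

\begin{lemma}\label{contract}
Let $V$ be a projective $T$-variety, $F$ a $T$-equivariant complex on $U^-\times V$, and $i$ the inclusion of $\{1\}\times V$. Then the natural map $\RG(V,i^!F)\to\RG_c(U^-\times V,F)$ is an isomorphism.
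\end{lemma}
\begin{proof}
Push forward along the proper map to $U^-$. The claim becomes the contraction principle (\cite{Spr}): the costalk of an equivariant complex at the attracting point is its compactly supported cohomology.
\end{proof}

The fiber product of $\mu_+$ and $\mu_-$ is
\[
Y_P=\{(g,x)\in UU^-\times X_P\mid gx=x\}.
\]
For $P=B$, let $\ep:Y\to T$ send $(g,hB)$ to the image of $h^{-1}gh$ in $B/U=T$. This is the difference between the trivializations of our torsor coming from $\mu_+$ and $\mu_-$.

\begin{theorem}\label{first}
The variety $Y_P$ is smooth of dimension $2\ell$, and
\[
\HH^i(A_P)\cong H_c^{i+2\ell+2\ell_P}(Y_P).
\]
Here internal degree $j$ corresponds to weight $2\ell+2\ell_P-j$. Likewise
\[
\RHom(\hK,\hK)\cong\RG_c(Y,\ep^*\cE)[2\ell]
\]
as complexes of $\kk$-modules, and this also holds $T$-equivariantly.
\end{theorem}
\begin{proof}
Consider the map
\[
\beta:U\times U^-\times X_P\to X_P\times X_P,\qquad (n,u,x)\mapsto(x,nux).
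\]
Under the Killing form, the annihilator of $\mn+\mn^-$ is $\mt$, whereas the annihilator of any parabolic subalgebra consists of nilpotent elements. So $\mn+\mn^-$ surjects onto every tangent space of $X_P$. It follows that $\beta$ is smooth, of relative dimension $\ell+\ell_P$. In particular $Y_P=\beta^{-1}(\Delta)$ is smooth of dimension $2\ell$.

Let $F$ be $\cK_P$ or $\hK$. Let $\pr:U\times U^-\times X_P\to U^-\times X_P$ be the projection, and put $i'(x)=(1,1,x)$ and $i=\pr\circ i'$. By equivariance, $\beta^*F\cong\pr^*\mu_-^*F$. Since $\Delta=\beta\circ i'$, we get
\begin{equation}\label{costalk}
\Delta^!F\cong i'^!\beta^*F[2\ell+2\ell_P]\cong i^!\mu_-^*F[2\ell_P].
\end{equation}
Lemmas~\ref{adj} and \ref{contract} now give
\[
\RHom(F,F)\cong\RG_c(U^-\times X_P,\mu_-^*F)[2\ell+2\ell_P].
\]
By base change, the right side is the stated cohomology of the fiber product. All these maps are $T$-equivariant. Each shift $[2]$ comes with a Tate twist $(1)$, so the claim about weights follows from Proposition~\ref{kernel}.
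\end{proof}

\begin{ex}\label{sl2}
Our running example is $G=SL_2$. We write $\Sigma$ for the surface $Y$ in this case. It consists of matrices
\[
\begin{pmatrix}1&s\\0&1\end{pmatrix}\begin{pmatrix}1&0\\t&1\end{pmatrix}
\]
together with an eigenline, and $\ep$ is the eigenvalue $\zeta$. Thus $\Sigma$ is obtained from the surface $st=\zeta+\zeta^{-1}-2$ by replacing the node with the Springer fiber $\CP^1$. It is connected and non-compact, and $\zeta:\Sigma\to\C^*$ has a section, given by $s=1$.
\end{ex}

\subsection{A second fiber product}
We can also use an attracting cell which moves with the point of $X$. Let $\Omega=G\times_TU^-$ and define
\[
c:\Omega\to X\times X,\qquad [g,u]\mapsto(gB,guB).
\]
Then $\Omega$ is the open set of triples $(x_0,x_1,x_2)\in X^3$ with $x_1$ opposite to both $x_0$ and $x_2$, and $c$ forgets $x_1$. So $c$ is smooth, and $\Omega_0=c^{-1}(\Delta)=G/T$ is an affine bundle of rank $\ell$ over $X$. The section $[gU,guU]$ trivializes our torsor over $\Omega$.

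The fiber product of $\mu_+$ and $c$ is the smooth variety
\[
Z=\{(n,gT)\in U\times G/T\mid g^{-1}ng\in U^-TU\}
\]
of dimension $3\ell$. The two trivializations on $Z$ differ by the map $\tau:Z\to T$ which takes the $T$-component of $g^{-1}ng$. Let
\[
\widetilde Z=\{(n,gT,\la)\in Z\times\mt\mid \tau(n,gT)=\exp(2\pi\sqrt{-1}\,\la)\}.
\]
This is a covering space of $Z$ with group $\Lambda$.

\begin{proposition}\label{second}
We have $\HH^i(A)\cong H_{2\ell-i}(Z)$, and there are isomorphisms of $\kk$-modules $\sH^i\cong H_{2\ell-i}(\widetilde Z)\otimes_{\C[\Lambda]}\kk$.
\end{proposition}
\begin{proof}
Let $k$ be the inclusion of $\Omega_0$ in $\Omega$. Let $F$ be an ordinary or twisted complex which is constructible with respect to products of Schubert cells. We claim that
\begin{equation}\label{tube}
\RG(X,\Delta^!F)[-2\ell]=\RG_c(\Omega_0,k^!c^*F)\longrightarrow\RG_c(\Omega,c^*F)
\end{equation}
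is an isomorphism. Both sides have bounded, finitely generated cohomology. By Nakayama's lemma we may assume that the coefficients are $\C$. By d\'evissage we may then assume that $F$ is the extension by zero of the constant sheaf on a stratum. In particular $F$ is $B\times B$-equivariant.

Let $F'$ be the cone of $k_*k^!c^*F\to c^*F$. We must show $\RG_c(\Omega,F')=0$. This vanishing is unaffected by pulling back to a torsor under a connected group. Indeed, the compactly supported cohomology sheaves of such a torsor are constant. So the Leray spectral sequence is zero if the cohomology below is zero, and otherwise its top corner survives.

Now consider the torsors
\[
\Omega\longleftarrow G\times U^-\longrightarrow (B\backslash G)\times U^-.
\]
The pullback of $c^*F$ to the middle is equivariant for $B\times T$, where $(b,t)$ sends $(g,u)$ to $(bgt^{-1},tut^{-1})$. Hence it descends to a $T$-equivariant complex on the right. The formation of $F'$ commutes with smooth pullback, and $\Omega_0$ corresponds to $u=1$. So the vanishing follows from Lemma~\ref{contract} for $V=B\backslash G$.

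By Lemma~\ref{adj}, \eqref{tube}, base change and Poincar\'e duality, we obtain
\[
\sH^i\cong H_c^{i+4\ell}(Z,\tau^*\cE)\cong H_{2\ell-i}(Z,\tau^*\cE),
\]
and similarly with constant coefficients. Since $\kk$ is flat over $\C[\Lambda]$, the result follows.
\end{proof}

\section{Stokes data and a paving}\label{sec:stokes}

The goal of this section is to understand the homology of $\widetilde Z$. As defined, it is only a complex manifold. We will give it an algebraic structure, for which the map to $Z$ is transcendental.

\subsection{Background on connections}
Fix $\xi\in\mt$ with $\al(\xi)>0$ for all positive roots $\al$. Consider a connection $\nabla$ on a $G$-bundle near $z=0$ with a double pole, and a frame at $0$ in which $\nabla=d-(\xi z^{-2}+\cdots)dz$. We call this a {\it framed germ}. The frame extends uniquely to a formal trivialization $\widehat F$ in which
\begin{equation}\label{normal}
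\nabla=d-(\xi z^{-2}+\la z^{-1})\,dz,\qquad\la\in\mt .
\end{equation}
The recursion for $\widehat F$ divides only by integers and by the numbers $\al(\xi)$, so it works in algebraic families. On a Stokes sector there is a unique horizontal section $\Phi$ asymptotic to $\widehat Fz^\la e^{-\xi/z}$. Let $h\in G$ be its monodromy. We need the following form of the irregular Riemann--Hilbert correspondence.

\begin{theorem}[{\cite[\S2]{Boa}}]\label{boalch}
For a suitable choice of sector, depending only on $\xi$, taking $(h,\la)$ is a bijection from isomorphism classes of framed germs to pairs with $\la\in\mt$ and $h\in U^-U\exp(2\pi\sqrt{-1}\,\la)$. In a holomorphic family, $\Phi$ and $(h,\la)$ vary holomorphically.
\end{theorem}

The two unipotent factors of $h$ are the Stokes multipliers. Changing the frame by $t\in T$ replaces $\Phi$ by $\Phi t$ and $h$ by $t^{-1}ht$.

We also need the classical normal form at a simple pole with nilpotent residue, which we place at $\infty$. There, any frame extends uniquely to a holomorphic trivialization in which $\nabla=d-\rho\,dz/z$ with $\rho$ constant, and this too holds in families. In particular, a holomorphic horizontal section of an associated vector bundle is determined by its value at $\infty$.

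\subsection{The moduli space}

\begin{definition}
Let $M$ be the moduli stack of triples $(E,\phi,\nabla)$. Here $E$ is a $G$-bundle on $\CP^1$, $\phi$ is a frame at $\infty$, and $\nabla$ is a connection on $E|_{\C^*}$ which has
\begin{itemize}
\item a double pole at $0$ with leading coefficient conjugate to $\xi$, and
\item at most a simple pole at $\infty$, with residue in $\mn$ with respect to $\phi$.
\end{itemize}
\end{definition}

This stack is of finite type over the stack of $G$-bundles. The lattice $\Lambda$ acts on it algebraically: the element $\nu$ reglues $E$ at $0$ so that $\widehat Fz^{-\nu}$ becomes a trivialization. This is independent of the frame at $0$, which is unique up to $T$.

\begin{lemma}\label{smooth}
The stack $M$ is a smooth separated algebraic space of pure dimension $3\ell$, locally of finite type.
\end{lemma}
\begin{proof}
Take two families over a base scheme, and a faithful representation $V$ of $G$. The horizontal homomorphisms between the associated vector bundles form a linear scheme $\operatorname{Spec}\Sym Q$, for a coherent sheaf $Q$ on the base. Evaluation at $\infty$ is a linear map from it to the trivial bundle with fiber $\End(V)$. This map is injective on fibers, hence a closed immersion by Nakayama's lemma.

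A horizontal homomorphism which is the identity at $\infty$ preserves all $G$-invariant tensors, since this can be checked at $\infty$. It is therefore an isomorphism of $G$-bundles. So the isomorphisms between our two families form a closed subscheme of the base. That is, the diagonal of $M$ is a closed immersion.

Deformations of a point are governed by the complex $\nabla:C^0\to C^1$. Here $C^0=\ad(E)(-\infty)$, and $C^1$ consists of those sections of $\ad(E)\otimes\Omega^1_{\CP^1}(2\cdot0+\infty)$ whose leading coefficient at $0$ is tangent to the orbit of $\xi$ and whose residue at $\infty$ lies in $\mn$. Since $C^1$ contains $\ad(E)\otimes\Omega^1_{\CP^1}(1\cdot 0)$, Serre duality embeds the dual of $\mathbb H^2$ in the space of horizontal sections of $\ad(E)$ vanishing at $0$. In the normal form \eqref{normal}, a formal horizontal section is a constant in $\mt$. Hence $\mathbb H^2=0$. Also $\mathbb H^0=0$, so $M$ is smooth of dimension
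\[
\chi(C^1)-\chi(C^0)=\big(2\dim G-r-(\ell+r)\big)-0=3\ell.\qedhere
\]
\end{proof}

\begin{proposition}\label{RH}
There is a $\Lambda$-equivariant biholomorphism $M\cong\widetilde Z$.
\end{proposition}
\begin{proof}
Take a point of $M$. In the normal form at $\infty$ determined by $\phi$ we have the horizontal section $\Psi=z^\rho$, with monodromy $n=\exp(2\pi\sqrt{-1}\,\rho)\in U$. Choose a frame at $0$ with leading coefficient $\xi$, and write $\Phi=\Psi g$ along a fixed ray. Then $h=g^{-1}ng$, and $(n,gT,\la)$ is a point of $\widetilde Z$ which does not depend on the frame. This defines a holomorphic map $M\to\widetilde Z$.

Conversely, let $(n,gT,\la)\in\widetilde Z$. By Theorem~\ref{boalch}, the pair $(g^{-1}ng,\la)$ determines a framed germ at $0$. Since $\exp:\mn\to U$ is bijective, $n$ determines the germ at $\infty$. There is a unique way to glue the two over $\C^*$ with $\Phi=\Psi g$, and the result is algebraic by GAGA. So our map is bijective. By Lemma~\ref{smooth} it is a map of complex manifolds of equal dimension, hence biholomorphic.

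Finally, $\widehat Fz^\la=(\widehat Fz^{-\nu})z^{\la+\nu}$. Thus $\nu\in\Lambda$ leaves $\Phi$ and $\Psi$ unchanged and replaces $\la$ by $\la+\nu$.
\end{proof}

\subsection{The paving}

\begin{theorem}\label{paving}
The space $\widetilde Z$ has no odd homology, and the Cartan--Leray spectral sequence
\[
E^2_{p,q}=H_p(\Lambda,H_q(\widetilde Z))\Longrightarrow H_{p+q}(Z)
\]
degenerates at $E^2$.
\end{theorem}
\begin{proof}
Let $\mathrm{Bun}$ be the stack of $G$-bundles on $\CP^1$ with a reduction to $B$ at $0$ and a reduction to $U$ at $\infty$. By the Birkhoff decomposition, bundles with reductions to $B$ at both points are labeled by the affine Weyl group. Each has as automorphism group the semidirect product of $T$ with a connected unipotent group, and $T$ acts simply transitively on the refinements to $U$ at $\infty$. Thus $\mathrm{Bun}$ is an increasing union of open substacks of finite type with finitely many points, and all its automorphism groups are connected and unipotent.

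The $B$-orbit of $\xi$ is $\xi+\mn$. So a point of $M$ has a unique reduction to $B$ at $0$ in which the leading coefficient lies in $\xi+\mn$. Together with $\phi U$, this defines a map $M\to\mathrm{Bun}$ of finite type. Once a point of $\mathrm{Bun}$ is fixed, both conditions on $\nabla$ are {\it affine linear}, and $\phi$ runs through a $U$-torsor. The corresponding stratum of $M$ is therefore empty, or the quotient of an affine space by a free action of a connected unipotent group. In the latter case it is smooth and has the cohomology of a point.

Now add the strata one at a time. Since $M$ is smooth, the Gysin sequences show that each finite open union of strata has no odd cohomology, and that its $H^{2k}$ is of Hodge type $(k,k)$. Passing to the limit, $H_q(M)$ vanishes for odd $q$ and is a union of Hodge structures of weight $-q$. With Proposition~\ref{RH}, this gives the first claim.

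The Cartan--Leray spectral sequence is that of the simplicial space $(\Lambda^p\times M)_{p\ge0}$. All its structure maps are algebraic, and each truncation is a filtered union of open truncated simplicial subspaces of finite type. By \cite[8.3.5]{Del}, the differentials are limits of morphisms of mixed Hodge structures. From $E^2$ on they change $q$, hence the weight, so they vanish.
\end{proof}

\begin{remark}
The Hodge weights in this proof come from the algebraic structure of $M$. They differ from the Frobenius weights of (O2), and will not be used again.
\end{remark}

\begin{corollary}\label{even}
The algebra $\sH$ is concentrated in even degrees. The algebra $\sH_T$ is free over $\Sym\mt^*$, with $\sH_T/\mt^*\sH_T=\sH$. Moreover
\[
\dim\HH^\bullet(A)=\dim\Tor_\bullet^\kk(\sH,\C).
\]
\end{corollary}
\begin{proof}
The first claim follows from Proposition~\ref{second} and Theorem~\ref{paving}. So does the last one, since $\Tor_p^\kk(\sH^i,\C)\cong H_p(\Lambda,H_{2\ell-i}(\widetilde Z))$. The spectral sequence $H^\bullet_T(\mathrm{pt})\otimes\sH\Rightarrow\sH_T$ degenerates by parity, which gives the second.
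\end{proof}

\section{Torus fixed points and the doubled Bruhat ring}\label{sec:fixed}

\subsection{Restriction to fixed points}
We return to $Y$. Its $T$-fixed points are the points $y_w=(1,wB)$ for $w\in W$. Let $U_w$ be the stabilizer of $wB$ in $U$. The stalk of $\hK$ at $(wB,wB)$ is $\RG_c(U_w,\kk)$, a shift of $\kk$. The action on this stalk is thus a homomorphism of $\widehat S$-algebras
\[
\chi_w:\sH_T\to\widehat S .
\]
On the other hand, Theorem~\ref{first} attaches to $\varphi\in\sH_T$ a class $[\varphi]\in H^\bullet_{c,T}(Y,\ep^*\cE)$.

\begin{lemma}\label{sign}
The restriction of $[\varphi]$ to $y_w$ is $\sgn(w)\,\delta\,\chi_w(\varphi)$.
\end{lemma}
\begin{proof}
We use the notation of the proof of Theorem~\ref{first}, and write $e$ for equivariant Euler classes. The class $\varphi\circ\iota$ lies in $H_T^\bullet(X,\Delta^!\hK)$. By \eqref{costalk} it corresponds to a class in $H_T^\bullet(X,i^!\mu_-^*\hK)$. Let $\sigma$ and $\sigma'$ be the images of these two classes in the stalk of $\hK$ at $(wB,wB)$, under $\Delta^!\to\Delta^*$ and $i^!\to i^*$ respectively.

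For a section of a smooth map, the transformation from $!$-restriction to $*$-restriction of a pulled back complex is multiplication by the Euler class of the relative tangent bundle. We use this to compute $i'^!\to i'^*$ on $\beta^*\hK\cong\pr^*\mu_-^*\hK$ in two ways, factoring $i'$ through $\beta^{-1}(\Delta)$ and through $\pr^{-1}(\{1\}\times X)$. This gives
\[
\frac{e(\mn)\,e(\mn^-)}{e(T_{wB}X)}\,\sigma=e(\mn)\,\sigma'.
\]
As $e(T_{wB}X)=\sgn(w)e(\mn^-)$, we get $\sigma'=\sgn(w)\sigma$. The class we want is the image of $\sigma'$ under restriction to $1\in U_w$. This restriction sends $\iota$ to $e(\mn)=\delta$, and hence sends $\sigma$ to $\delta\chi_w(\varphi)$.
\end{proof}

\subsection{The rank one case}
Let $\al$ be a positive root and $T_\al$ the identity component of its kernel. The fixed points of $T_\al$ in $UU^-$ lie in the root subgroup $SL_2$. Its fixed points in $X$ form one $\CP^1$ for each pair $\{w,s_\al w\}$. So $Y^{T_\al}$ is a disjoint union of copies of the surface $\Sigma$ of Example~\ref{sl2}, on which $T$ acts through $\al$. On the copy containing $y_w$ and $y_{s_\al w}$ we have $\ep=\gamma\circ \zeta$, where $\gamma=\pm w^{-1}\al^\vee$. The tangent weights of $\Sigma$ at both fixed points are $\al$ and $-\al$.

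\begin{lemma}\label{r1}
The image of the restriction of $H^\bullet_{c,T}(\Sigma,\ep^*\cE)$ to the two fixed points is
\[
\{(\al f,\al f')\mid f,f'\in\widehat S,\ f+f'\in(\al,\gamma)\}.
\]
\end{lemma}
\begin{proof}
The torus $T_\al$ acts trivially on $\Sigma$, and $H^0_c(\Sigma,\ep^*\cE)=0$. Hence every restriction is divisible by $\al$, say equal to $(\al f,\al f')$. Modulo $\gamma$ the local system is constant, so we can integrate over $\Sigma$. By the localization formula the integral is $-(f+f')/\al$, and it must lie in $\widehat S/(\gamma)$. This proves one inclusion.

For the other we exhibit three classes. The first fixed point gives $(-\al^2,0)$, and the Springer fiber $\CP^1$ gives $\pm(\al,-\al)$. Next, choose a loop at the first fixed point along which $\zeta$ winds once around $0$; it exists by Example~\ref{sl2}. Rotating it by the compact torus gives an equivariant map $S^2\to\Sigma$ which sends both poles to this point. Here the torus rotates the sphere through $\al$. The pullback of $\ep^*\cE$ to $S^2$ is constant, and its given trivializations at the two poles differ by $e^{\pm\gamma}$. By the localization formula, the push-forward of a generating section restricts to $\pm(\al(1-e^{\pm\gamma}),0)$. Since $1-e^{\pm\gamma}$ is a unit multiple of $\gamma$, these three elements generate the stated module.
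\end{proof}

\subsection{An isomorphism of algebras}
Let $\widehat R=R\otimes_S\widehat S$. By flatness, this is the subring of $\bigoplus_W\widehat S$ defined by the same congruences as $R$.

\begin{theorem}\label{ring}
The maps $\chi_w$ define an isomorphism of $\widehat S$-algebras $\sH_T\cong\widehat R$. In particular, $R$ is free over $\Sym\mt^*$.
\end{theorem}
\begin{proof}
The variety $Y$ is closed in $U\times U^-\times X$, which is covered by $T$-stable affine spaces whose weights are roots. So the compactly supported equivariant cohomology of $Y\setminus Y^T$, with coefficients in $\ep^*\cE$, is killed by a power of $\delta$. Likewise that of $Y\setminus Y^{T_\al}$ is killed by a power of $\delta/\al$.

Since $\sH_T$ is free over $\Sym\mt^*$, Lemma~\ref{sign} now shows that $\chi=(\chi_w)$ is injective. Let $\mathfrak q\subset\Sym\mt^*$ be a prime of height one. If $\mathfrak q$ contains no root, then $\chi(\sH_T)_{\mathfrak q}=\bigoplus_W\widehat S_{\mathfrak q}$. If $\mathfrak q=(\al)$, then $\delta/\al$ is a unit at $\mathfrak q$. By Lemmas~\ref{sign} and \ref{r1}, $\chi(\sH_T)_{\mathfrak q}$ is then the set of tuples in $\bigoplus_W\widehat S_{\mathfrak q}$ with
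\[
f_w-f_{s_\al w}\in(\al,w^{-1}\al^\vee)\widehat S_{\mathfrak q}\quad\text{for all }w.
\]

A free module over $\Sym\mt^*$ is the intersection of its localizations at the primes of height one. Apply this to $\sH_T$ and to $\widehat S$. We find that $\chi(\sH_T)$ consists of the tuples in $\bigoplus_W\widehat S$ satisfying the localized congruences. These are equivalent to the original ones, because $\widehat S/(\al,w^{-1}\al^\vee)$ is free over the domain $\Sym\mt^*/(\al)$.

For the last claim, $\Tor_1^{\Sym\mt^*}(R,\C)$ is a finitely generated graded $\Sym\mt$-module whose completion vanishes. So it is zero, and the graded module $R$ is free.
\end{proof}

\section{Hochschild cohomology}\label{sec:HH}

\subsection{The principal block}

\begin{theorem}\label{principal}
The bigraded ring $\HH^\bullet(A)$ has an increasing multiplicative filtration $F_0\subseteq\dots\subseteq F_r=\HH^\bullet(A)$ whose associated graded ring is isomorphic to $\Tor^S_\bullet(R,\C)$. Under this isomorphism,
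\[
\operatorname{gr}^F_p\HH^{2a-p}(A)_{2b-2a}\cong\sT_p^{a,b}.
\]
\end{theorem}
\begin{proof}
Let $\kk\otimes\bigwedge\mt$ be the Koszul resolution of $\C$. This is a finite free complex and a commutative dg algebra. So the dg algebra $\RHom(\hK,\hK)\otimes\bigwedge\mt$ computes the ring $\Ext^\bullet(\cK,\cK)=\HH^\bullet(A)$. Filtering by exterior degree gives a multiplicative spectral sequence
\begin{equation}\label{ss}
\Tor_p^\kk(\sH^q,\C)\Longrightarrow\HH^{q-p}(A).
\end{equation}
It degenerates by the dimension count in Corollary~\ref{even}. By the same corollary and Theorem~\ref{ring}, its initial term is the algebra
\[
\Tor^\kk_\bullet(\widehat R/\mt^*\widehat R,\C)=\Tor_\bullet^S(R,\C).
\]
As $\mt^*$ has cohomological degree $2$ and $\kk$ has degree $0$, we have $q=2a$.

It remains to find the internal degree. By Theorem~\ref{first}, \eqref{ss} is the spectral sequence for $\RG_c(Y,\ep^*\cE)\otimes^L_\kk\C$. The local system $\cE$ is a limit of unipotent local systems. These have compatible mixed structures, in which $\mt=H_1(T)\subset\kk$ has weight $-2$. So Frobenius acts on \eqref{ss}, and it commutes with restriction to the fixed points. There $\mt^*=H_T^2(\mathrm{pt})$ has weight $2$. Taking into account the factor $\delta$ in Lemma~\ref{sign}, we see that $\sT^{a,b}_p$ contributes to $H_c^{2\ell+2a-p}(Y)$ in weight $2\ell+2a-2b$. By Theorem~\ref{first}, this is internal degree $2b-2a$.
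\end{proof}

\begin{ex}
In our running example $S=\C[\al,\al^\vee]$, and $R$ consists of the pairs of polynomials with equal constant terms. As a module it is $S\oplus(\al,\al^\vee)$. The non-zero Tor groups are $\sT_0^{0,0}$, $\sT_0^{0,1}$, $\sT_1^{1,1}$ and $\sT_0^{1,0}$, each of dimension one. They give
\[
\HH^0(A)_0,\qquad\HH^0(A)_2,\qquad\HH^1(A)_0,\qquad\HH^2(A)_{-2}.
\]
The first two form the center, the third is spanned by the grading derivation, and the last by the deformation of the highest weight.
\end{ex}

\subsection{Parabolic and singular blocks}

\begin{theorem}\label{parabolic}
For every $P$ there are isomorphisms
\[
\HH^i(A_P)_j\cong\HH^{i+j}(A_P^!)_{-j}\cong\bigoplus\operatorname{Hom}_{W_P}(\sgn,\sT_p^{a,b}),
\]
where the sum is over all $p,a,b$ with $i=2(a-\ell_P)-p$ and $j=2(b-a+\ell_P)$.
\end{theorem}
\begin{proof}
Let $\pi_P:\widetilde G_P=\{(g,x)\in G\times X_P\mid gx=x\}\to G$ be the Grothendieck--Springer map, so that $Y_P=\pi_P^{-1}(UU^-)$. This map is small. Over the regular semisimple locus, $\pi=\pi_B$ is a Galois cover with group $W$, and $\pi_P$ is its quotient by $W_P$. Hence $W$ acts on $\pi_*\C$, with $W_P$-invariants $\pi_{P*}\C$ (\cite{BM}). Thus
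\begin{equation}\label{inv}
H_c^\bullet(Y_P)=H_c^\bullet(Y)^{W_P}.
\end{equation}

The map $\ep$ is defined on all of $\widetilde G$, and it is $W$-equivariant over the regular semisimple locus. The group $W$ acts on $\cE$, semilinearly over $\kk$. By smallness we obtain a semilinear action on $\pi_*\ep^*\cE$. It is compatible with conjugation by $T$ and reduces to the previous action. So $W$ acts on $H^\bullet_{c,T}(Y,\ep^*\cE)$ and on the spectral sequence \eqref{ss}.

We claim that restriction to the fixed points intertwines this action with the action $(v\cdot f)_w=v(f_{wv})$ on $\bigoplus_W\widehat S$. Consider the equivariant cohomology sheaves of the restriction of $\pi_*\ep^*\cE$ to $T\subset G$. The sections $t\mapsto(t,wB)$ of $\pi$ define a map from these sheaves to a local system on $T$, whose stalk at $1$ is $\bigoplus_W\widehat S$. Over the regular elements this map is $W$-equivariant, since the deck transformations permute the sections by right multiplication. A map to a local system is determined on a dense open set. So it is also equivariant at $1$, and the claim follows.

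By Lemma~\ref{sign}, the action on $H^\bullet_{c,T}(Y,\ep^*\cE)\cong\widehat R$ is therefore the action from the introduction tensored with $\sgn$. By the proof of Theorem~\ref{principal}, the weight $2\ell+2a-2b$ part of $H_c^{2\ell+2a-p}(Y)$ has $\sgn\otimes\sT^{a,b}_p$ as its $p$-th graded piece. Taking $W_P$-invariants is exact. The formula for $A_P$ now follows from \eqref{inv} and Theorem~\ref{first}, and the one for $A_P^!$ from (O3).
\end{proof}

\subsection{Explicit classes and arc algebras}
We finish by writing down some classes. Since $R$ is free over $\Sym\mt^*$, the groups $\sT_p^{a,b}$ are the homology of the Koszul complex $(R/\mt^*R)\otimes\bigwedge\mt$.

For $f\in\Sym\mt^*$ and $y\in\mt$, the tuples $f'=(wf)_w$ and $y'=(w^{-1}y)_w$ lie in $R$. The part of $R$ with $b=0$ is the usual fixed point presentation of $H_T^\bullet(X)$. So $f\mapsto f'$ identifies the coinvariant algebra $C=H^\bullet(X)$ with the part of $R/\mt^*R$ with $b=0$. This identification is $W$-equivariant.

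\begin{lemma}\label{fields}
Let $\kappa_1,\dots,\kappa_p\in\Sym\mt^*\otimes\mt$ be $W$-invariant vector fields on $\mt$, and let $f\in C$. Then
\[
f\,\kappa_1\wedge\dots\wedge\kappa_p\in C\otimes\textstyle\bigwedge^p\mt
\]
is a cycle in the Koszul complex. If it is non-zero, then so is its homology class.
\end{lemma}
\begin{proof}
Let $\kappa=\sum f_k\otimes y_k$ be invariant, with $(y_k)$ a basis of $\mt$. The $f_k$ have no constant term, since $\mt^W=0$. By invariance, $\sum(wf_k)y_k=\sum f_k(w^{-1}y_k)$ for all $w$. Thus the differential of $\kappa$ is $\sum f_k'y_k=\sum f_ky_k'$, which lies in $\mt^*R$. So $\kappa$ is a cycle, and so are the products above. They lie in degree $b=p$, where the $(p+1)$-st term of the complex is zero.
\end{proof}

\begin{corollary}
Let $m_1,\dots,m_r$ be the exponents of $W$. Then $A$ has derivations of degrees $2m_1-2,\dots,2m_r-2$ whose cup product in $\HH^r(A)$ is non-zero.
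\end{corollary}
\begin{proof}
The gradients of the basic invariants give classes in $\sT_1^{m_k,1}$. Their determinant is a non-zero multiple of $\delta$, which is non-zero in $C$. So their product is non-zero by Lemma~\ref{fields}. Now exchange $\mt$ and $\mt^*$ using the Killing form, and replace $w$ by $w^{-1}$. This preserves the congruences defining $R$, so we also get classes in $\sT_1^{1,m_k}$ with non-zero product. By Theorem~\ref{principal}, they lift to classes in $\HH^1(A)_{2m_k-2}$ with non-zero product.
\end{proof}

Now let $G=SL_{m+n}$ and $W_P=S_m\times S_n$. Then $X_P$ is a Grassmannian, and $A_P$ is the extended arc algebra $K_m^n$ by \cite{Str09}. This is the convolution algebra of \cite{SW}. Theorem~\ref{parabolic} describes all of its Hochschild cohomology, and the class found in \cite{BW} turns out to be the last of a series.

\begin{corollary}
If $m,n\geq2$, then $\HH^i(K_m^n)_{2-i}\neq0$ for every even $i$ with $4\le i\le2mn-4$.
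\end{corollary}
\begin{proof}
Let $x_1,\dots,x_{m+n}$ be the standard coordinates on $\mt$, and put $p_k=x_1^k+\dots+x_m^k$. This lies in $C^{W_P}=H^\bullet(X_P)$. For $k=1,2$, let $\kappa_k$ be the invariant vector field with
\[
\kappa_k(x_s)=x_s^k-\frac1{m+n}\sum_tx_t^k .
\]
Let $\delta_P$ be the product of the positive roots of the Levi factor. For $0\le d\le mn-4$, consider
\[
\omega_d=\delta_P\,p_1^d\,\kappa_1\wedge\kappa_2 .
\]
It transforms by the sign character of $W_P$, and it has $p=b=2$ and $a=\ell_P+d+3$. These degrees correspond to $i=2d+4$ and $j=2-i$. By Theorem~\ref{parabolic} and Lemma~\ref{fields}, it suffices to show that $\omega_d\neq0$ in $C\otimes\bigwedge^2\mt$.

Contracting $\omega_d$ with the differentials of $p_1$ and $p_2$ gives $2\delta_Pp_1^d(p_1p_3-p_2^2)\in C$. Multiplication by $\delta_P$ is injective on $C^{W_P}$. So we only need to see that $p_1^{mn-4}(p_1p_3-p_2^2)$ has non-zero integral over $X_P$. In terms of Schur polynomials,
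\[
p_1p_3-p_2^2=s_{31}-3s_{22}+s_{211}.
\]
For a partition $\la$ of $4$, the integral of $p_1^{mn-4}s_\la$ is, up to a common sign, the number of standard tableaux on the complement of $\la$ in the $m\times n$ rectangle. By the hook length formula (see \cite{Sta}), this number is a positive constant independent of $\la$ times
\[
\prod_{\square\in\la}\frac{(m+c(\square))(n-c(\square))}{h(\square)},
\]
where $c$ is the content and $h$ the hook length. Our integral is thus a non-zero multiple of
\[
mn(m^2-1)(n^2-1)\left(\frac{(m+2)(n-2)}8-\frac{3mn}{12}+\frac{(m-2)(n+2)}8\right).
\]
The last factor equals $-1$, and the result follows.
\end{proof}

The degeneration of \eqref{ss} came from the algebraic structure on $M$, where we have no description of the product. This leaves the following open.

\begin{question}
Is the filtration in Theorem~\ref{principal} split by an algebra grading, so that $\HH^\bullet(A)$ itself is isomorphic to $\Tor^S_\bullet(R,\C)$ as a ring?
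\end{question}

\begin{thebibliography}{BBAMY}

\bibitem[BW]{BW} S.~Barmeier and Z.~Wang, \emph{$A_\infty$ deformations of extended Khovanov arc algebras and Stroppel's conjecture}, \textsf{arXiv:2211.03354}.

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein, and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[BBM]{BBM} A.~Beilinson, R.~Bezrukavnikov, and I.~Mirkovi\'c, \emph{Tilting exercises}, Mosc. Math. J. \textbf{4} (2004), 547--557.

\bibitem[BGS]{BGS} A.~Beilinson, V.~Ginzburg, and W.~Soergel, \emph{Koszul duality patterns in representation theory}, J. Amer. Math. Soc. \textbf{9} (1996), 473--527.

\bibitem[BBAMY]{BBAMY} R.~Bezrukavnikov, P.~Boixeda Alvarez, M.~McBreen, and Z.~Yun, \emph{Non-abelian Hodge moduli spaces and homogeneous affine Springer fibers}, \textsf{arXiv:2209.14810}.

\bibitem[Boa]{Boa} P.~Boalch, \emph{$G$-bundles, isomonodromy, and quantum Weyl groups}, Int. Math. Res. Not. (2002), no.~22, 1129--1166.

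\bibitem[BAL]{BAL} P.~Boixeda Alvarez and I.~Losev, \emph{Affine Springer fibers, Procesi bundles, and representations}, \textsf{arXiv:2104.09543}.

\bibitem[BM]{BM} W.~Borho and R.~MacPherson, \emph{Partial resolutions of nilpotent varieties}, Ast\'erisque \textbf{101--102} (1983), 23--74.

\bibitem[BLPPW]{BLPPW} T.~Braden, A.~Licata, C.~Phan, N.~Proudfoot, and B.~Webster, \emph{Localization algebras and deformations of Koszul algebras}, Selecta Math. (N.S.) \textbf{17} (2011), 533--572.

\bibitem[Bru]{Bru} J.~Brundan, \emph{Symmetric functions, parabolic category $\cO$, and the Springer fiber}, Duke Math. J. \textbf{143} (2008), 41--79.

\bibitem[Del]{Del} P.~Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES \textbf{44} (1974), 5--77.

\bibitem[GKM]{GKM} M.~Goresky, R.~Kottwitz, and R.~MacPherson, \emph{Homology of affine Springer fibers in the unramified case}, Duke Math. J. \textbf{121} (2004), 509--561.

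\bibitem[GH]{GH} E.~Gorsky and M.~Hogancamp, \emph{Hilbert schemes and $y$-ification of Khovanov--Rozansky homology}, Geom. Topol. \textbf{26} (2022), 587--678.

\bibitem[Gri]{Gri} E.~Grimont, \emph{A quiver presentation of the type D arc algebras and intrinsic formality of $\mathbb D_4$}, \textsf{arXiv:2610.05259}.

\bibitem[Kas]{Kas} M.~Kashiwara, \emph{Representation theory and $D$-modules on flag varieties}, Ast\'erisque \textbf{173--174} (1989), 55--109.

\bibitem[Kel]{Kel} B.~Keller, \emph{Derived invariance of higher structures on the Hochschild complex}, preprint, 2003.

\bibitem[Kop]{Kop} C.~Koppensteiner, \emph{Hochschild cohomology of torus equivariant D-modules}, Int. Math. Res. Not. (2020).

\bibitem[ST]{ST} P.~Seidel and R.~Thomas, \emph{Braid group actions on derived categories of coherent sheaves}, Duke Math. J. \textbf{108} (2001), 37--108.

\bibitem[Soe]{Soe} W.~Soergel, \emph{Kategorie $\cO$, perverse Garben und Moduln \"uber den Koinvarianten zur Weylgruppe}, J. Amer. Math. Soc. \textbf{3} (1990), 421--445.

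\bibitem[Spr]{Spr} T.~A. Springer, \emph{A purity result for fixed point varieties in flag manifolds}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{31} (1984), 271--282.

\bibitem[Sta]{Sta} R.~Stanley, \emph{Irreducible symmetric group characters of rectangular shape}, S\'em. Lothar. Combin. \textbf{50} (2004), Art. B50d.

\bibitem[Str09]{Str09} C.~Stroppel, \emph{Parabolic category $\cO$, perverse sheaves on Grassmannians, Springer fibres and Khovanov homology}, Compos. Math. \textbf{145} (2009), 954--992.

\bibitem[Str10]{Str10} C.~Stroppel, \emph{Schur--Weyl dualities and link homologies}, Proceedings of the International Congress of Mathematicians (Hyderabad, 2010), Vol.~III, 1344--1365.

\bibitem[SW]{SW} C.~Stroppel and B.~Webster, \emph{2-block Springer fibers: convolution algebras and coherent sheaves}, Comment. Math. Helv. \textbf{87} (2012), 477--520.

\bibitem[Tri]{Tri} M.-T. Trinh, \emph{From the Hecke category to the unipotent locus}, \textsf{arXiv:2106.07444}.

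\end{thebibliography}
\end{document}
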